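\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\def\D{\mathbf{D}}
\def\diff{\mathrm{D}}
\def\Oh{\mathcal{O}}
\def\bbC{\mathbb{C}}
\def\bbP{\mathbb{P}}
\def\bbE{\mathbb{E}}
\def\mcE{\mathcal{E}}
\def\mcZ{\mathcal{Z}}
\def\prob{\mathrm{Prob}}
\def\dist{\mathrm{dist}}
\def\Id{\mathrm{Id}}
\def\e{\mathrm{e}}
\newenvironment{algo}[1]{\par\medskip\noindent\begin{minipage}{\textwidth}\hrule\smallskip\textbf{Algorithm} \textsc{#1}\par\smallskip\hrule\smallskip}{\par\smallskip\hrule\end{minipage}\par\medskip}

\title{Weighted $L_\infty$-norms, volume-preserving homotopies\\ and the average cost of computing a complex zero}
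\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cucker, Erg\"ur and Tonelli-Cueto used the $L_\infty$-norm to show that a linear homotopy finds a zero of $n$ random complex equations of degree at most $\D$ in $\Oh(n^3\D^2\log\D)$ steps on average. We take the $L_\infty$-norm over an ellipsoid adapted to the Jacobian, and we never compute it. This lowers the number of steps to $\Oh(n\sqrt{\D}\log^{3/2}(n\D))$, and to $\Oh(n\log^{3/2}(n\D))$ for equal degrees. Combining this norm with a volume-preserving flow for underdetermined systems, we solve Smale's 17th problem at average cost $\Oh(\sqrt n\,N\log^{9/2}N)$, where $N$ is the input size and no equation is linear. The best previous bounds were $\Oh(n^6\D^4N)$ and $\Oh(n\D^{3/2}N^{3/2})$. For quadratic systems, whose size is of order $n^3$, the exponent of $n$ drops from $5.5$ to $3.5$.
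\end{abstract}

\section{Introduction}

A step of a continuation method cannot leave the region in which the system looks linear, and the size of that region depends on the norm used to measure it. For polynomial systems the usual choice is the Weyl norm. Cucker, Erg\"ur and Tonelli-Cueto~\cite{CET} showed that the $L_\infty$-norm leads to far fewer steps. They also identified the obstacle to turning fewer steps into a lower cost: no efficient way of computing this norm is known.

In this paper we take the supremum over a different set, an ellipsoid determined by the Jacobian at the current point, and we use the resulting norm only in the analysis. This makes the steps both longer and cheaper. It also shows that a zero of an underdetermined system can be moved much faster than a zero of a square one, which leads to a second and better algorithm.
\smallskip

\noindent{\bf Complexity paradigm.} Smale's 17th problem~\cite{Smale} concerns the average cost of computing an approximate zero of $n$ homogeneous complex equations in $n+1$ variables. The input has degrees at most $\D$ and $N$ coefficients, and it follows the Kostlan--Shub--Smale (KSS) distribution. Following Shub and Smale~\cite{Bez1}, polynomial bounds were obtained by Beltr\'an and Pardo~\cite{BP09,BP11} with a randomized algorithm and, after the work of B\"urgisser and Cucker~\cite{BC11}, by Lairez~\cite{La17} with a deterministic one. We count the operations of a real number machine that can take square roots and draw Gaussian numbers. The table lists the best average bounds known to us, up to constant factors, when all degrees are at least $2$. Here $\omega$ is the exponent of matrix multiplication.

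\begin{center}\small
\begin{tabular}{llll}
\hline
 & steps & total cost & cost for $\D=2$\\
\hline
Beltr\'an, Pardo \cite{BP11} & $n\D^{3/2}N$ & $n\D^{3/2}N^2$ & $n^7$\\
Armentano et al.\ \cite{ABBCS} & $n\D^{3/2}N^{1/2}$ & $n\D^{3/2}N^{3/2}$ & $n^{5.5}$\\
Lairez \cite{La20} & $n^4\D^2$ & $n^6\D^4N$ & $n^9$\\
Cucker, Erg\"ur, Tonelli-Cueto \cite{CET} & $n^3\D^2\log\D$ & --- & $n^{4.5+\omega}$\\
\hline
Theorem~\ref{theo:linear} & $n\sqrt\D\log^{3/2}(n\D)$ & $n\sqrt\D\,N\log^{5/2}N$ & $n^4\log^{5/2}n$\\
Theorem~\ref{theo:main} & $\sqrt n\log^{7/2}N$ & $\sqrt n\,N\log^{9/2}N$ & $n^{3.5}\log^{9/2}n$\\
\hline
\end{tabular}
\end{center}

\noindent{\bf Choice of the norm.} Consider a random system of $m\le n$ equations at a random zero, and let $\ell=n-m+1$. The $j$th smallest singular value of the normalized Jacobian $A$ is typically of order $(\ell+j)/\sqrt n$. So only a few directions are badly conditioned, whereas a Euclidean estimate treats all of them as if they were. We weight the variables by $(A^*A)^{1/4}$ and the equations by $(AA^*)^{-1/4}$. The supremum of a random form over the resulting ellipsoid is then governed by the sum of the inverse singular values, which for $m=n$ exceeds its largest term only by a logarithmic factor. For equal degrees, it follows that replacing $b\geq\ell$ of the equations by new ones takes about $\sqrt{nb}/\ell$ steps (Theorem~\ref{theo:tame}).
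\smallskip

\noindent{\bf Considered algorithms.} Firstly, in Section~\ref{sec:linear}, we keep the start system and the linear path of~\cite{BP11,CET} and change the rule for the steps. Here $b=n$ and $\ell=1$, which gives about $n$ steps. This improves the bound of~\cite[\S5.3]{CET} on the same path.

Secondly, in Section~\ref{sec:under}, we impose the equations in stages. Each early stage adds half of the missing equations, so $b\approx\ell$. The last few equations are added one at a time, so $b=\ell=1$. In both cases a stage takes at most about $\sqrt n$ steps. The analysis is possible because the Moore--Penrose flow between complex varieties preserves volume, so that the current point remains a uniformly distributed zero.

Both algorithms certify their output, so it is always correct. We do not study finite precision. For bounded degree, a factor $\sqrt n$ still separates our bound from the cost of reading the input, and we do not know whether it can be removed.
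\smallskip

\noindent{\bf Related work.} The gain from the randomness of the direction of the path is due to~\cite{ABBCS}. Steps based on higher derivatives appear in~\cite{HL,La20}, and Lairez suggested in~\cite{La20} that they might also help outside his rigid setting. Running an uncertified continuation and validating its result is done in~\cite{BCL}. Underdetermined systems were analyzed in~\cite{Bez4,BP07} and, over the reals, in~\cite{MoSu}. Adding equations successively is the principle of regeneration~\cite{HSW}. The preservation of volume is the classical argument of Moser for symplectic fibrations~\cite{McS}, and hiding a numerical error under added noise is a familiar device in the analysis of samplers. To our knowledge, the weighted norm and the combination of these tools are new.
\smallskip

\noindent{\bf Organization of the paper.} Section~\ref{sec:random} describes random pairs of a system and a zero, and the flow that preserves their distribution. Section~\ref{sec:norm} estimates the weighted norm. Sections~\ref{sec:linear} and~\ref{sec:under} contain the two algorithms. The letters $C$ and $c$ denote positive universal constants that may change between occurrences. Constants with an index are fixed.

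\section{Random systems and their zeros}\label{sec:random}

The input $f=(f_1,\dots,f_n)$ consists of forms in $X_0,\dots,X_n$ of degrees $d_1\le\dots\le d_n=\D$, where $\D\ge2$. Its size $N=\sum_i\binom{n+d_i}{n}$ satisfies $N\ge n\D$ and $N\ge2^{\min\{n,\D\}}$. We also consider systems $q=(q_1,\dots,q_m)$ with $m\le n$ and $\deg q_i\le d_i$. For such a system, $\mcZ(q)\subseteq\bbP^n$ is its zero set, $\Delta$ is the diagonal matrix of its degrees, and
\[
\delta:=\max_i\deg q_i,\qquad \ell:=n-m+1.
\]
Points of $\bbP^n$ are represented by unit vectors, and $\dist$ is the Fubini--Study distance.

\subsection{Systems in a chart}

The Weyl norm of a form $\sum c_\alpha\binom d\alpha^{1/2}X^\alpha$ of degree $d$ is $(\sum|c_\alpha|^2)^{1/2}$. The form is \emph{KSS} if the $c_\alpha$ are independent standard complex Gaussians, with $\bbE|c_\alpha|^2=1$. For systems, $\|q\|_W^2=\sum\|q_i\|_W^2$, and a KSS system has independent KSS components. Both notions are unitarily invariant. The Weyl norm of a form is the Frobenius norm of its symmetric tensor. Hence, for $k\le d=\deg q_i$ and $U$ unitary,
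\begin{equation}\label{eq:weyl}
\|\diff^kq_i(y)\|\le d^k\|q_i\|_W\|y\|^{d-k},\qquad \|q\circ U-q\|_W\le\delta\|U-\Id\|\,\|q\|_W.
\end{equation}
If $\dist(z,\zeta)\le\varepsilon$, then a rotation $U$ with $\|U-\Id\|\le\varepsilon$ takes $\zeta$ to $z$.

The \emph{chart at $z$} is the map $x\mapsto z+x$ from $z^\perp$ to $\bbP^n$. It does not increase distances. In it we write
\[
Q(x):=\Delta^{-1/2}q(z+x)=\sum_{k\ge0}Q_k(x),\qquad A=A(q,z):=Q_1,
\]
where $Q_k$ is homogeneous of degree $k$. For a system named $p$ we write $P$ and $P_k$. Taking $z=e_0$ shows that, if $q$ is KSS, the components of all the $Q_k$ are independent and
\begin{equation}\label{eq:jets}
Q_{k,i}=\Big(\tfrac1d\tbinom dk\Big)^{1/2}\cdot(\text{a KSS form of degree $k$ on $z^\perp$}),\qquad d=\deg q_i.
\end{equation}
The map $q\mapsto A(q,z)$ is an orthogonal projection onto matrices with the Frobenius norm. The orthogonal projection onto the systems vanishing at $z$ is
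\[
\Pi_zq:=\big(q_i-q_i(z)(z^*X)^{\deg q_i}\big)_i .
\]
It satisfies $\|q-\Pi_zq\|_W=\|q(z)\|$ and $A(\Pi_zq,z)=A(q,z)$.

A system and its Jacobian can be evaluated with $\Oh(N)$ operations and no divisions, by Horner's rule and~\cite{BaSt}. So a Newton iteration costs $\Oh(N+n^3)$. A monomial involves at most $\min\{n+1,\D\}=\Oh(\log N)$ variables. With tables of powers and factorials, we can therefore draw a KSS system, apply $\Pi_z$, or add to each $q_i$ a form $(z^*X)^{\deg q_i-1}l_i(X)$ with $l_i$ linear, at cost $\Oh(N\log^2N)$.

\subsection{Standard pairs}

A random pair $(q,z)$ is \emph{standard} if $q$ is KSS and $z$ is uniform on $\mcZ(q)$ with respect to the Fubini--Study volume. Almost all $\mcZ(q)$ have the same volume, by the theorems of Wirtinger and B\'ezout. The Kac--Rice formula states that $\bbE\int_{\mcZ(q)}\varphi(q,z)\,\mathrm dz$ is a constant multiple of $\int_{\bbP^n}\bbE[\varphi(\Pi_zq,z)\det(AA^*)]\,\mathrm dz$. This gives the following known description (cf.~\cite{BP07,BP11} and \cite[\S17.5]{Condition}).

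\begin{prop}\label{prop:std}
In a standard pair, $z$ is uniform on $\bbP^n$. Given $z$, the matrix $A$ has density proportional to $\det(AA^*)\e^{-\|A\|_F^2}$, and the $Q_k$ with $k\ge2$ are independent of $A$ and distributed as in~\eqref{eq:jets}.\qed
\end{prop}

The following procedure, \textsc{Extend}, appends an equation of a given degree to a pair with $m<n$. Draw a KSS form and project it by $\Pi_z$, obtaining $g$. Let $a'$ be the component of the row $A(g,z)$ orthogonal to the rows of $A(q,z)$. Draw a standard complex Gaussian $\xi$, and modify the linear part of $g$ by multiplying $a'$ by $(1+|\xi|^2/\|a'\|^2)^{1/2}$. This changes the law of $\|a'\|^2$ from $\mathrm{Gamma}(n-m)$ to $\mathrm{Gamma}(n-m+1)$. In other words, it multiplies the density of $g$ by $\|a'\|^2/(n-m)$. Appending $g$ multiplies $\det(AA^*)$ by $\|a'\|^2$. By Proposition~\ref{prop:std}, \textsc{Extend} therefore takes standard pairs to standard pairs, and so does deleting the last equation. Appending any number of equations costs $\Oh(N\log^2N+n^3)$ in total, using Gram--Schmidt.

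The next bound is of a type going back to Edelman~\cite{Edelman}; see also~\cite{ChDo}.

\begin{prop}\label{prop:sing}
Let $s_1\le\dots\le s_m$ be the singular values of $A$ for a standard pair. For $u,y>0$,
\[
\prob\Big(s_j\le \frac{u(\ell+j)}{\sqrt{n+1}}\Big)\le(\e u)^{2(\ell+j)}
\qquad\text{and}\qquad
\prob\big(\|A^\dagger\|_F^2>yn\big)\le\frac{C}{y^2}.
\]
In particular, $\bbE\|A^\dagger\|_F^2\le Cn$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:std}, $AA^*$ has the law of $GG^*$ for an $m\times(n+1)$ standard Gaussian matrix $G$. By interlacing, the $j$th smallest eigenvalue of $GG^*$ is at least the least eigenvalue of its leading block of size $r=m-j+1$. Let $a=n+1-r=\ell+j-1$. The eigenvalues of this block have joint density
\[
Z_{r,a}^{-1}\prod_ix_i^a\e^{-x_i}\prod_{i<k}(x_i-x_k)^2,\qquad Z_{r,a}=\prod_{i=1}^ri!\,(i+a-1)!.
\]
Using $(x_i-x)^2\le x_i^2$ for $x_i\ge x$, the density of the least one is at most
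\[
r\,x^a\,\frac{Z_{r-1,a+2}}{Z_{r,a}}=\frac{(n+1)!\;x^a}{(r-1)!\,a!\,(a+1)!}.
\]
So $\prob(s_j^2\le x)\le((n+1)x)^{a+1}/((a+1)!)^2$, and $k!\ge(k/\e)^k$ gives the first bound. If none of these events occurs, then $\|A^\dagger\|_F^2\le(n+1)/u^2$. A union bound gives the second, because $\ell+j\ge2$.
\end{proof}

\subsection{Moving a zero}

Fix a nonempty set $I\subseteq\{1,\dots,m\}$. A \emph{triple} $(q,p,z)$ consists of a system $q$, a zero $z$ of $q$, and a system $p$ with the same degrees whose components outside $I$ vanish. It is \emph{standard} if $(q,z)$ is standard and $p_I$ is KSS and independent of $(q,z)$. We denote this law by $\nu$. A set or function of triples is \emph{invariant} if it is unchanged by $(q,p,z)\mapsto(q\circ U,p\circ U,U^{-1}z)$ for all unitary $U$.

Let $R_\theta(q,p)=(q_\theta,p_\theta)$ be obtained by replacing $(q_I,p_I)$ with
\[
(q_I\cos\theta+p_I\sin\theta,\;p_I\cos\theta-q_I\sin\theta).
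\]
Then $\mcZ(q_\theta)=\mcZ(q+p\tan\theta)$ for $|\theta|<\pi/2$, and $R_{\pi/2}$ puts $p_I$ in the place of $q_I$. We move the zero with the unique velocity that keeps it on $\mcZ(q_\theta)$ and is orthogonal to this variety:
\begin{equation}\label{eq:flow}
\dot z_\theta=-\big(\diff q_\theta(z_\theta)|_{z_\theta^\perp}\big)^\dagger\,\dot q_\theta(z_\theta),\qquad z_0=z.
\end{equation}
This motion depends only on the family of zero sets. For $m=n$ it is the usual continuation of $z$. Put $\Phi_\theta(q,p,z):=(q_\theta,p_\theta,z_\theta)$.

\begin{prop}\label{prop:flow}
The flow $\Phi_\theta$ is defined for all $\theta$ at $\nu$-almost every triple. It commutes with the unitary group and preserves $\nu$.
\end{prop}

\begin{proof}
The systems having a zero at which $A$ is not surjective form a proper algebraic set. Almost surely this set avoids $q$ and $q_{\pi/2}$, and so it meets the line $q+\bbC p$ in finitely many points. Since the law of $p$ is unchanged by a phase, almost surely none of these points lies on $q+\mathbb Rp$. Then $Y=\{(\theta,z)\mid q_\theta(z)=0\}$ is a manifold with compact smooth fibers over $\theta$, and~\eqref{eq:flow} defines a complete vector field $V=\partial_\theta+\dot z$ on it.

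Let $\Omega$ be the pull-back to $Y$ of the Fubini--Study form. The tangent space of a fiber is a complex subspace orthogonal to $\dot z$, so $\Omega(V,v)=0$ for every $v$ in it. These vectors and $V$ span the tangent space of $Y$, hence $\iota_V\Omega=0$. As $\mathrm d\Omega=0$, Cartan's formula shows that the flow preserves $\Omega$. The volume form of a fiber is $\Omega^{n-m}/(n-m)!$, so the flow takes the uniform distribution on $\mcZ(q)$ to that on $\mcZ(q_\theta)$. Finally, $R_\theta$ preserves the Gaussian law of $(q,p)$. Equivariance is clear from~\eqref{eq:flow}.
\end{proof}

The algorithms use the parameter $t\in[0,1]$, with $\theta(t):=\arctan\frac t{1-t}$. Up to scaling, $q_{\theta(t)}$ has the components $(1-t)q_i+tp_i$ for $i\in I$, so no trigonometric functions are needed. For $0\le t'-t\le\frac12$,
\begin{equation}\label{eq:tan}
\tan\big(\theta(t')-\theta(t)\big)=\frac{t'-t}{\frac12+2(t-\frac12)(t'-\frac12)}\le3(t'-t).
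\end{equation}

\section{An $L_\infty$-norm adapted to the Jacobian}\label{sec:norm}

Let $(q,p,z)$ be a triple and $0<\lambda\le s_1(A)$. Let $T:=(AA^*)^{1/4}$. Let $S$ be the positive operator on $z^\perp$ that equals $(A^*A)^{1/4}$ on $(\ker A)^\perp$ and $\lambda^{1/2}\Id$ on $\ker A$. For a map $F:z^\perp\to\bbC^m$ we put
\[
\widehat F(u):=T^{-1}F(S^{-1}u).
\]
The inverses of $S$ and $T$ have norm at most $\lambda^{-1/2}$, and all $m$ singular values of $\widehat A$ equal $1$. We write $\|\cdot\|_{\infty,\rho}$ for the supremum of the norm over $\|u\|\le\rho$, that is, over the ellipsoid $\|Sx\|\le\rho$.

\begin{defi}
Let $c_0:=1/100$. The triple is \emph{$(\lambda,\rho,h)$-tame} if $\lambda\le s_1(A)$, $\rho\le c_0\sqrt{\lambda/\delta}$, and
\[
\|\diff\widehat Q-\widehat A\|_{\infty,\rho}\le c_0,\qquad h\|\diff\widehat P\|_{\infty,\rho}\le c_0,\qquad h\|\widehat P(0)\|\le c_0\rho.
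\]
\end{defi}

Tameness is invariant and does not depend on the representative of $z$. The bound on $\rho$ ensures that $\|x\|\le c_0/\sqrt\delta$ on the ellipsoid. We will see that a tame triple allows a step of length about $h$. The next theorem says that $h$ can be chosen from the Jacobian alone.

\begin{theo}\label{theo:tame}
There are constants $c_1,c_2\in(0,1)$ with the following property. Let $(q,p,z)$ be a standard triple, let $L\ge1+\ln n$ be an integer, and let
\[
\chi^2\ge\max\Big\{\ell,\;\sum_{i\in I}\frac{\delta}{\deg q_i}\Big\}.
\]
Let $\lambda\in(0,\ell/\sqrt n\,]$ be a function of the singular values of $A$, and put
\[
\rho:=\frac{c_1\lambda^{3/2}}{\sqrt{L\ell\delta}},\qquad h:=\frac{c_2\lambda^2\sqrt m}{L^{3/2}\ell\chi}.
\]
Then $h\le1$, and the probability that $\lambda\le s_1(A)$ but the triple is not $(\lambda,\rho,h)$-tame is at most $C\e^{-L}$.
\end{theo}

We will use the following multilinear form of Chevet's inequality.

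\begin{prop}\label{prop:chevet}
Let $S$ and $T$ be fixed positive operators whose inverses have operator norm at most $a$ and Frobenius norm at most $w$, where $a\sqrt L\le w$. Let $F=(\beta_i\phi_i)_{i\le m}$, where $0\le\beta_i\le\beta$ and the $\phi_i$ are independent KSS forms of degree $k\ge1$. With probability at least $1-\e^{-kL}$,
\[
\|\diff\widehat F\|_{\infty,\rho}\le4k^{5/2}\beta\,aw\,(a\rho)^{k-1}\qquad\text{for all }\rho>0.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:tame}]
We have $h\le\sqrt{\ell m}/n\le1$. We condition on $z$ and work on the event $\lambda\le s_1$, discarding events of total probability $C\e^{-L}$.

By Proposition~\ref{prop:sing} with $u=\e^{-2}$, we may assume that $s_j\ge(\ell+j)/(\e^2\sqrt{n+1})$ for all $j>L$. Since $\sqrt n\le\ell/\lambda$,
\[
\|T^{-1}\|_F^2\le\|S^{-1}\|_F^2=\frac{n-m}\lambda+\sum_j\frac1{s_j}\le\frac{\ell+L}\lambda+C\sqrt n\,(1+\ln n)\le\frac{C_1L\ell}\lambda=:w^2,
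\]
for a constant $C_1\ge1$. Put $a:=\lambda^{-1/2}$ and $\kappa:=aw$. Then $a\sqrt L\le w$ and $\kappa\ge\sqrt{n/\ell}\ge1$. Moreover,
\[
y:=a\rho\sqrt\delta=c_1\sqrt{C_1}/\kappa .
\]
For small $c_1$ we have $y\le c_0$, which is the required bound on $\rho$.

The $Q_k$ with $k\ge2$ and the $P_k$ are independent of $A$. By~\eqref{eq:jets}, Proposition~\ref{prop:chevet} applies to each of them, for $k\geq1$, with $\beta^2=\delta^{k-1}/k!$. A union bound over $k$ gives
\[
\|\diff\widehat Q-\widehat A\|_{\infty,\rho}\le\kappa\sum_{k\ge2}\frac{4k^{5/2}}{\sqrt{k!}}\,y^{k-1}\le C\kappa y\le Cc_1,
\qquad
\|\diff\widehat P\|_{\infty,\rho}\le C\kappa .
\]
Also $h\kappa\le Cc_2\lambda\sqrt m/(\sqrt\ell\,\chi)\le Cc_2$.

It remains to bound $\widehat P(0)=T^{-1}P_0$. We may assume that $|p_i(z)|^2\le2L$ for all $i$, and so $\|P_0\|^2\le2L\chi^2/\delta$. The law of $A$ is invariant under left multiplication by unitary matrices. Thus, given $P_0$ and the $s_j$, the ratio $\|T^{-1}P_0\|/\|P_0\|$ is distributed as $\|\mathrm{diag}(s_j^{-1/2})\vartheta\|$, with $\vartheta$ uniform on the unit sphere of $\bbC^m$. This function of $\vartheta$ is $a$-Lipschitz and has mean at most $w/\sqrt m$. By concentration on the sphere~\cite[Theorem~5.1.4]{Vershynin}, we may assume that it is at most $(w+Ca\sqrt L)/\sqrt m\le Cw/\sqrt m$. Hence
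\[
h\|\widehat P(0)\|\le Ch\,\frac{w\sqrt L\,\chi}{\sqrt{m\delta}}\le\frac{Cc_2}{c_1}\,\rho .
\]
We conclude by choosing first $c_1$ and then $c_2$ small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chevet}]
We may assume $\beta=1$. We can write $\phi_i(x)=G(e_i,x,\dots,x)$, where $G$ is a $(k+1)$-linear form with independent standard Gaussian coefficients. Let $E_0$ be the image of the unit ball under $\mathrm{diag}(\beta_i)\overline{T^{-1}}$, and let $E_1=\dots=E_k$ be the image of the unit ball under $S^{-1}$. The product rule gives
\[
\|\diff\widehat F\|_{\infty,\rho}\le k\rho^{k-1}\Gamma,\qquad\Gamma:=\sup_{x_j\in E_j}\mathrm{Re}\,G(x_0,\dots,x_k).
\]
Each $E_j$ has radius at most $a$, so
\[
\|x_0\otimes\dots\otimes x_k-x_0'\otimes\dots\otimes x_k'\|^2\le(k+1)a^{2k}\sum_j\|x_j-x_j'\|^2 .
\]
The increments of our process are therefore dominated by those of $\sqrt{k+1}\,a^k\sum_j\mathrm{Re}(g_j^*x_j)$, where the $g_j$ are independent standard Gaussian vectors. Since $\bbE\sup_{x\in E_j}\mathrm{Re}(g_j^*x)\le w$, the Sudakov--Fernique inequality~\cite[Theorem~7.2.11]{Vershynin} yields $\bbE\,\Gamma\le(k+1)^{3/2}a^kw$. As a function of $G$, $\Gamma$ is $a^{k+1}$-Lipschitz. By Gaussian concentration, with probability at least $1-\e^{-kL}$,
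\[
\Gamma\le\bbE\,\Gamma+\sqrt{kL}\,a^{k+1}\le4k^{3/2}a^kw.\qedhere
\]
\end{proof}

\section{Linear homotopy for computing complex zeros}\label{sec:linear}

From now on, $C_0$ is a sufficiently large constant, $L\ge C_0\ln(n\D)$ is an integer parameter, and
\[
M:=3^LN,\qquad\varepsilon:=M^{-20}.
\]
In this section $m=n$, and so $\ell=1$.

\subsection{Description of the linear homotopy}

Put $\chi:=(\sum_{i\in I}\delta/\deg q_i)^{1/2}$, so that $1\le\chi^2\le n\D$, and $K_L:=L^{3/2}\chi\sqrt n$. We apply Theorem~\ref{theo:tame} with
\begin{equation}\label{eq:step}
\lambda(q,z):=\big(n+\|A(q,z)^{-1}\|_F^2\big)^{-1/2},\qquad\text{which gives}\qquad h(q,z)=\frac{c_2\,n\,\lambda(q,z)^2}{K_L}.
\end{equation}
No norm of the system occurs in this step length.

\begin{algo}{Track}
\textbf{Input:} a triple $(q,p,z)$ with $m=n$, the parameter $L$, a budget $B$.

Examine the interval $[0,1]$, where \emph{examining} $[t,t']$ means the following.
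\begin{itemize}
\item If $t'-t\le h(q_{\theta(t)},z)/6$, make a \emph{step}: apply $\lceil\log_2\log_2(1/\varepsilon)\rceil$ Newton iterations to the map $x\mapsto q_{\theta(t')}(z+x)$ on $z^\perp$, starting at $0$, and replace $z$ by the normalization of $z+x$.
\item Otherwise examine the left half of $[t,t']$ and then its right half.
\end{itemize}
Give up rather than examine more than $B$ intervals or divide by zero.

\textbf{Output:} the final point $z$, unless the algorithm gave up.
\end{algo}

We say that $z$ \emph{passes the test} for $f$ if
\begin{equation}\label{eq:test}
\D^{3/2}\,\|f\|_W\,\|A(f,z)^{-1}\|_F^2\,\|f(z)\|\le c_3,
\end{equation}
where $c_3$ is the constant of Proposition~\ref{prop:test} below. The test costs $\Oh(N\log N+n^3)$. As usual, an \emph{approximate zero} is a point from which the projective Newton method converges immediately and quadratically to a zero~\cite[Definition~16.34]{Condition}.

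\begin{algo}{LinearSolve}
\textbf{Input:} a system $f$.

Draw a standard pair $(g,\zeta)$ with the degrees of $f$, using \textsc{Extend}. Let $I=\{1,\dots,n\}$.

For $j=0,1,2,\dots$: run \textsc{Track} on $(g,f,\zeta)$ with $L=\lceil C_0\ln(n\D)\rceil+8j$ and $B=2^jK_L$. If it returns a point that passes the test, output this point and halt.

\textbf{Postcondition:} the output is an approximate zero of $f$.
\end{algo}

\subsection{Average complexity analysis of \textsc{LinearSolve}}

\begin{theo}\label{theo:linear}
Algorithm \textsc{LinearSolve} is correct. On a KSS input it halts with probability $1$, and its average number of steps is
\[
\Oh\bigg(\Big(n\D\sum_{i=1}^n\frac1{d_i}\Big)^{1/2}\log^{3/2}(n\D)\bigg).
\]
This is $\Oh(n\sqrt\D\log^{3/2}(n\D))$ in general and $\Oh(n\log^{3/2}(n\D))$ for equal degrees. The average number of Newton iterations, each of cost $\Oh(N+n^3)$, obeys the same bounds with the exponent $5/2$ on the logarithm.
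\end{theo}

The proof rests on three results. We call a triple $(q,p,\zeta)$ \emph{good} if $\|q\|_W$, $\|p\|_W$ and $\lambda(q,\zeta)^{-2}$ are at most $M$ and the triple is tame, with the parameters of Theorem~\ref{theo:tame} and~\eqref{eq:step}. By that theorem, Proposition~\ref{prop:sing} and Markov's inequality, a standard triple is good with probability at least $1-C\e^{-L}$.

\begin{prop}\label{prop:newton}
Let $(q,p,\zeta)$ be good and $\dist(z,\zeta)\le\varepsilon$. Then $\frac12\le h(q,z)/h(q,\zeta)\le2$. For $0\le\tau\le h(q,\zeta)$, the Newton iterations of a step, applied to $q+\tau p$ in the chart at $z$, produce a point within $\varepsilon$ of the continuation of $\zeta$ along $q+sp$, $0\le s\le\tau$.
\end{prop}

\begin{prop}\label{prop:track}
There is an invariant set $\mcE$ of triples with
\[
\nu(\mcE)\le C\big(2^{-L/4}+(K_L/B)^{3/2}\big)
\]
such that, for every triple $X\notin\mcE$, the triple $\Phi_{\pi/2}(X)$ is good and \textsc{Track} returns a point within $\varepsilon$ of its zero. On every input, \textsc{Track} costs $\Oh(B(N+n^3)\log\log M)$.
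\end{prop}

\begin{prop}\label{prop:test}
There is a constant $c_3>0$ such that every $z$ satisfying~\eqref{eq:test} is an approximate zero of $f$. Moreover, \eqref{eq:test} holds whenever some system $q$ satisfies
\[
q(z)=0,\qquad\|f-q\|_W\le M^{-7},\qquad\|q\|_W\le M,\qquad\|A(q,z)^{-1}\|_F^2\le M.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:linear}]
Correctness is the first part of Proposition~\ref{prop:test}. The triple $(g,f,\zeta)$ is standard. Suppose that it lies outside the set $\mcE$ of round $j$. Then \textsc{Track} returns a point $z=U\zeta'$, where $f(\zeta')=0$ and $\|U-\Id\|\le\varepsilon$. By~\eqref{eq:weyl}, the second part of Proposition~\ref{prop:test} applies with $q=f\circ U^{-1}$. So round $j$ is unsuccessful with probability at most $C2^{-3j/2}$.

Round $j+1$ is run only if round $j$ is unsuccessful. With $L_0=\lceil C_0\ln(n\D)\rceil$, the average number of steps is thus at most
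\[
C\sum_{j\ge0}2^{-3j/2}\,2^j\,(L_0+8j)^{3/2}\chi\sqrt n=\Oh(L_0^{3/2}\chi\sqrt n).
\]
No independence between rounds is used. A step has $\Oh(\log\log M)=\Oh(L)$ Newton iterations, since $N\le n(\D+1)^n$. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:newton}]
Let $U\zeta=z$ with $\|U-\Id\|\le\varepsilon$. Working with a system in the chart at $z$ is the same as working with its composition with $U$ in the chart at $\zeta$. For $0\le s\le\tau$, the system $e_s:=(q+sp)\circ U-(q+sp)$ has Weyl norm at most $2\D\varepsilon M\le2M^{-18}$. In particular, $A(q\circ U,\zeta)$ is within $2M^{-18}$ of $A(q,\zeta)$, whose inverse has norm at most $M^{1/2}$. This proves the first claim.

Let $E_s$ be the expression of $e_s$ in the chart at $\zeta$. On the ellipsoid, $\|\zeta+x\|^\delta\le2$. So~\eqref{eq:weyl} gives $\|\widehat E_s(0)\|\le2M^{-17}$ and $\|\diff\widehat E_s\|_{\infty,\rho}\le4M^{-16}$, while $\rho\ge M^{-2}$. By tameness, $F_s:=\widehat Q+s\widehat P+\widehat E_s$ satisfies
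\[
\|\diff F_s-\widehat A\|_{\infty,\rho}\le3c_0,\qquad\|F_s(0)\|\le2c_0\rho .
\]
As $\widehat A$ is unitary, $u\mapsto u-\widehat A^{-1}F_s(u)$ is a contraction of the ball of radius $\rho$. Hence $F_s$ has a unique zero $u_s$ in this ball. It is nondegenerate, it depends continuously on $s$, and $\|u_s\|\le\rho/40$. The point $U^{-1}\zeta$ is a zero of $q\circ U$, and its coordinate $x$ satisfies $\|Sx\|\le2\varepsilon M^{1/2}\le\rho$. So this point corresponds to $u_0$, and $U(\zeta+S^{-1}u_s)$ is the continuation of $\zeta$.

Cauchy's estimate gives $\|\diff^2F_\tau\|\le6c_0/\rho$ on the ball of radius $\rho/2$, where also $\|(\diff F_\tau)^{-1}\|\le2$. The errors $\eta_k$ of Newton's method for $F_\tau$, started at $0$, therefore satisfy $\eta_0\le\rho/40$ and $\eta_{k+1}\le\eta_k^2/\rho$, and the iterates stay in that ball. Thus $\eta_k\le\rho\,2^{-2^k}$. Newton's method commutes with linear changes of variables and of equations, and $\|S^{-1}\|\rho\le1$. The second claim follows.
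\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:track}]
Let $X$ be standard. By Proposition~\ref{prop:flow}, so is every $X_t:=\Phi_{\theta(t)}(X)$. Let $h_t$ be the value of~\eqref{eq:step} at $X_t$. Call a dyadic interval $[t,t+2^{-i}]$ \emph{long} if $2^{-i}>h_t/12$. By Proposition~\ref{prop:sing}, this has probability at most $C\min\{1,K_L2^{-i}\}^2$. Let $Y_i$ be the number of long dyadic intervals of length $2^{-i}$, and let $Y:=1+2\sum_{i\ge0}Y_i$. By Minkowski's inequality,
\[
(\bbE\,Y^{3/2})^{2/3}\le1+C\sum_{i\ge0}2^i\min\{1,K_L2^{-i}\}^{4/3}\le CK_L .
\]
Put $i_0:=\lfloor L/2\rfloor$. Let $\mcE$ consist of the triples at which the flow is undefined and those for which one of the following holds:
\begin{enumerate}
\item $Y>B$;
\item $Y_{i_0}>0$;
\item $X_t$ is not good for some multiple $t\in[0,1]$ of $2^{-i_0}$.
\end{enumerate}
These events have probability at most $C(K_L/B)^{3/2}$, $CK_L^22^{-i_0}$ and $C2^{i_0}\e^{-L}$, respectively. Since $K_L^2\le L^3n^2\D\le C2^{L/4}$, the bound on $\nu(\mcE)$ follows.

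Let $X\notin\mcE$. We show by induction that every examined interval $[t,t']$ has length at least $2^{-i_0}$, and that its examination starts with a point within $\varepsilon$ of the zero of $X_t$. By the first claim of Proposition~\ref{prop:newton}, an interval is split only if it is long, and then its length exceeds $2^{-i_0}$. If instead a step is made, then~\eqref{eq:tan} gives $\tau:=\tan(\theta(t')-\theta(t))\le h_t$. Up to scaling of the equations, $q_{\theta(t')}$ equals $q_{\theta(t)}+\tau p_{\theta(t)}$, so the second claim applies. This completes the induction, and at most $Y\le B$ intervals are examined. The cost bound is immediate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
We use the following theorem of Shub and Smale~\cite[Theorems~16.1 and~16.38]{Condition}: if $f(\zeta)=0$ and $\D^{3/2}\|f\|_W\|A(f,\zeta)^{-1}\|\,\dist(z,\zeta)$ is below a universal constant, then $z$ is an approximate zero of $f$.

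Scale $f$ so that $\|f\|_W=1$. Let $\mu:=\|A(f,z)^{-1}\|_F\ge1$ and $r:=2\mu\|f(z)\|\le2c_3/(\D^{3/2}\mu)$. Let $F$ be the expression of $f$ in the chart at $z$. By~\eqref{eq:weyl}, $\|\diff^2F(x)\|\le2\D^{3/2}$ for $\|x\|\le r$. For small $c_3$, the map $x\mapsto x-A(f,z)^{-1}F(x)$ is therefore a contraction of this ball, and $f$ has a zero $\zeta$ with $\dist(z,\zeta)\le r$. Rotating $z$ to $\zeta$ changes $f$ by at most $\D r\le2c_3/\mu$, so $\|A(f,\zeta)^{-1}\|\le2\mu$. The quantity in the quoted theorem is then at most $4c_3$.

Under the hypotheses of the second part, $\|f(z)\|\le M^{-7}$, $\|f\|_W\le2M$ and $\|A(f,z)^{-1}\|_F^2\le4M$. So the left-hand side of~\eqref{eq:test} is at most $8M^{-7/2}\le c_3$.
\end{proof}

\section{Homotopy through underdetermined systems}\label{sec:under}

When $m<n$, the zeros are not isolated, and Newton's method does not correct errors along $\mcZ(q)$. A numerical trajectory may thus drift far from the exact one. We do not try to prevent this, since only the distribution of the current triple matters. We integrate each step accurately and then hide its error under a slightly larger Gaussian perturbation of the system.

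\subsection{Description of the algorithm}

We keep $L$, $M$ and $\varepsilon$ as in Section~\ref{sec:linear}, and put $\sigma:=M^{-10}$. We need two procedures. The first is given by the next result.

\begin{prop}\label{prop:taylor}
There is a procedure \textsc{Taylor}, of cost $\Oh((N+n^3)\log^3M)$, which takes a triple $X$ and a number $\tau\geq0$ and has the following property. If $X$ is $(\lambda,\rho,h)$-tame for some parameters with $\tau\le h/2$, then it returns a point within $\varepsilon$ of the zero of $\Phi_{\arctan\tau}(X)$.
\end{prop}

The second, \textsc{Repair}, takes $(q,p,z)$, where $z$ need not be a zero of $q$. It draws independent KSS systems $g$ and $g'$ with the degrees of $q$, the latter supported on $I$, and returns the triple
\[
\big(\Pi_z(q+\sigma g),\;p+\sigma g',\;z\big).
\]
Below, $C_2$ is a sufficiently large constant.

\begin{algo}{Attempt}
\textbf{Input:} a system $f$ and an integer $j\ge0$.

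Set $L\leftarrow\lceil C_0\ln N\rceil+8j$, $m\leftarrow0$, $z\leftarrow e_0$, and let $q$ be the empty system.
\smallskip

\textbf{Phase 1.} While $n-m\ge2L$:
\begin{enumerate}
\item Set $m'\leftarrow n-\lfloor(n-m)/2\rfloor$, $I\leftarrow\{m+1,\dots,m'\}$, $m\leftarrow m'$ and $\ell\leftarrow n-m+1$.
\item \textsc{Extend} $(q,z)$ by equations of degrees $d_i$, $i\in I$. Set $p_I\leftarrow f_I$ and $K\leftarrow\lceil C_2L^2\sqrt{n/\ell}\,\rceil$.
\item For $k=1,\dots,K$, with $\alpha=\theta(k/K)-\theta((k-1)/K)$, make a \emph{step}:\\
$z\leftarrow\textsc{Taylor}((q,p,z),\tan\alpha)$; \ $(q,p)\leftarrow R_\alpha(q,p)$; \ $(q,p,z)\leftarrow\textsc{Repair}(q,p,z)$.
\item Discard $p$.
\end{enumerate}
\textbf{Phase 2.} While $m<n$:
\begin{enumerate}
\item Set $m\leftarrow m+1$ and $I\leftarrow\{m\}$.
\item \textsc{Extend} $(q,z)$ by one equation of degree $d_m$ and then by $n-m$ linear ones. Set $p_m\leftarrow f_m$.
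\item $z\leftarrow\textsc{Track}(q,p,z)$ with budget $B=2^jL^{5/2}\sqrt n$;\\
$(q,p)\leftarrow R_{\pi/2}(q,p)$; \ $(q,p,z)\leftarrow\textsc{Repair}(q,p,z)$.
\item Discard $p$ and the last $n-m$ equations of $q$.
\end{enumerate}
Give up if \textsc{Track} gives up or a division by zero is required.

\textbf{Output:} $z$, if it passes the test~\eqref{eq:test} for $f$.
\end{algo}

Algorithm \textsc{FastSolve} runs \textsc{Attempt}$(f,j)$ for $j=0,1,2,\dots$ until there is an output.

\subsection{Average complexity analysis of \textsc{FastSolve}}

The following is the main theorem of this paper.

\begin{theo}\label{theo:main}
Every output of \textsc{FastSolve} is an approximate zero of its input. On a KSS input it halts with probability $1$. On average, it makes $\Oh(\sqrt n\log^{7/2}N)$ steps and its total cost is
\[
\Oh\big(\sqrt n\,(N+n^3)\log^{9/2}N\big).
\]
\end{theo}

For the analysis, we allow a random triple to take an extra value, \texttt{fail}, which we assign when certain exceptional events occur. The algorithm need not detect these events. Functions of triples are extended by $\varphi(\texttt{fail}):=1$.

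\begin{defi}
A random triple $X$ is \emph{$\eta$-standard} if $\bbE\,\varphi(X)\le\int\varphi\,\mathrm d\nu+\eta$ for every invariant measurable function $\varphi$ with values in $[0,1]$. The definition for pairs is the same.
\end{defi}

Taking $\varphi=0$ shows that $X=\texttt{fail}$ with probability at most $\eta$. Consider a random operation that is unitarily equivariant in law and takes standard objects to standard objects. It also takes $\eta$-standard objects to $\eta$-standard ones, since averaging an invariant function over the operation gives an invariant function. This applies to \textsc{Extend} (with the value \texttt{fail} where $A$ is not surjective), to attaching an independent KSS system $p$, and to discarding $p$ or the last equations.

\begin{prop}\label{prop:repair}
Let $X$ be $\eta$-standard, let $\alpha$ be fixed, and write $\Phi_\alpha(X)=(q,p,\zeta)$. Let $\mcE$ be an invariant set, and let $z$ be a function of $X$ such that $\dist(z,\zeta)\le\varepsilon$ whenever $X\notin\mcE$. Let $X':=\textsc{Repair}(q,p,z)$. Declare $X'=\texttt{fail}$ if $X=\texttt{fail}$, if $X\in\mcE$, or if one of $q,p,g,g'$ has Weyl norm above $M$. Then $X'$ is $(\eta+\nu(\mcE)+C\e^{-L})$-standard. Unless $X'=\texttt{fail}$, its pair of systems is within $M^{-8}$ of $(q,p)$.
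\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Correctness follows from Proposition~\ref{prop:test}. We fix $j$ and bound the probability that \textsc{Attempt}$(f,j)$ has no output. The initial pair is $0$-standard, because invariant functions on $\bbP^n$ are constant. Whenever a block $f_I$ is attached, it has not been used before in this attempt, so it is KSS and independent of the current pair. Hence $\eta$ increases only through Proposition~\ref{prop:repair}.
\smallskip

\textbf{Phase 1.} If this phase takes place, then $n>L\ge\log_2N\ge\min\{n,\D\}$, and so $\D\le L$. In every stage we have $m\ge n/2$, $\ell>L$ and $|I|\le\ell$. We can thus apply Theorem~\ref{theo:tame} with $\chi^2=L\ell$ and $\lambda=\ell/(\e^2\sqrt{n+1})$, which gives
\[
h\ge c\,L^{-2}\sqrt{\ell/n}.
\]
By Proposition~\ref{prop:sing}, the event $s_1<\lambda$ has probability at most $\e^{-2\ell}$. So the set $\mcE$ of triples that are not tame, or at which the flow is undefined, has $\nu(\mcE)\le C\e^{-L}$. For large $C_2$, \eqref{eq:tan} gives $\tan\alpha\le3/K\le h/2$. By Propositions~\ref{prop:taylor} and~\ref{prop:repair}, each step increases $\eta$ by at most $C\e^{-L}$. The values of $\ell$ decrease geometrically and stay above $L$, so the whole phase has $\Oh(L^{3/2}\sqrt n)$ steps.
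\smallskip

\textbf{Phase 2.} There are at most $2L$ stages. In each, the system is square and its largest degree is $d_m$, because the degrees are sorted. So $\chi=1$ and $B=2^jLK_L$. By Propositions~\ref{prop:track} and~\ref{prop:repair}, each stage increases $\eta$ by at most $C(2^{-L/4}+(2^jL)^{-3/2})$.
\smallskip

\textbf{The final test.} Adding up, the final pair $(q,z)$ is $\eta$-standard with
\[
\eta\le C\big(2^{-L/5}+2^{-3j/2}\big)\le C2^{-3j/2}.
\]
Therefore, except with probability $C2^{-3j/2}$, it is not \texttt{fail} and it satisfies $\|q\|_W\le M$ and $\|A(q,z)^{-1}\|_F^2\le M$. In that case the attempt has not given up. The rotations of a stage compose to $R_{\pi/2}$, so without the calls to \textsc{Repair} the final system would be exactly $f$. Rotations are linear isometries, there are fewer than $M$ calls, and each call moves the systems by at most $M^{-8}$. Hence $\|f-q\|_W\le M^{-7}$, and $z$ passes the test by Proposition~\ref{prop:test}.
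\smallskip

\textbf{Cost.} We have $\log M=\Oh(L)$. On every input, Phase~1 costs $\Oh(L^{3/2}\sqrt n\cdot(N+n^3)L^3)$. Phase~2 examines at most $2^{j+1}L^{7/2}\sqrt n$ intervals, at cost $\Oh((N+n^3)\log L)$ each. The calls to \textsc{Extend} and \textsc{Repair} are dominated by these terms. So attempt $j$ makes $\Oh(2^j\sqrt nL^{7/2})$ steps and costs $\Oh(2^j\sqrt n(N+n^3)L^{9/2})$. It is run with probability at most $C2^{-3j/2}$, and $L=\Oh(\log N+j)$. Summing over $j$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:taylor}]
In the chart at $z$, the Fubini--Study metric at $x$ is a scalar multiple of $G:=\Id-xx^*/(1+x^*x)$. Let $J:=\diff Q(x)+s\,\diff P(x)$. Along $q+sp$, the motion~\eqref{eq:flow} is therefore the solution of
\begin{equation}\label{eq:kkt}
G\dot x+J^*y=0,\qquad J\dot x=-P(x),\qquad x(0)=0,
\end{equation}
where $y\in\bbC^m$ is a Lagrange multiplier. The procedure computes the Taylor polynomial of $x(s)$ of degree $r:=\lceil\log_2(1/\varepsilon)\rceil$, evaluates it at $\tau$, and returns the corresponding point of $\bbP^n$.

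If $x$ is known modulo $s^{k+1}$, then $P(x)$, $J$ and $G$ are obtained modulo $s^{k+1}$ with $\Oh(N+n^3)$ operations on truncated power series, conjugation acting on the coefficients. We solve~\eqref{eq:kkt} order by order, after inverting the constant term of its matrix. This gives $\dot x$ modulo $s^{k+1}$, and so $x$ modulo $s^{k+2}$. The $r$ rounds cost $\Oh((N+n^3)r^3)$.

To bound the error, put $u=Sx$ and rescale $y$. Then~\eqref{eq:kkt} becomes
\begin{equation}\label{eq:kkt2}
\begin{pmatrix}\lambda S^{-1}GS^{-1}&\widehat J^{\,*}\\ \widehat J&0\end{pmatrix}\begin{pmatrix}\dot u\\ \widehat y\end{pmatrix}=\begin{pmatrix}0\\-\widehat P(u)\end{pmatrix},\qquad\widehat J=\diff\widehat Q(u)+s\,\diff\widehat P(u).
\end{equation}
At $u=0$ and $s=0$, in singular bases of $A$, the matrix is the direct sum of the blocks $\big(\begin{smallmatrix}\lambda/s_j&1\\1&0\end{smallmatrix}\big)$ and the identity of $\ker A$. Its inverse has norm at most $2$.

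Now let $s$ be complex, replace $\bar u$ by an independent variable $v$, and adjoin the conjugate equations. This means that $x^*$ becomes $(S^{-1}\bar v)^*$ and $\widehat J^{\,*}$ becomes $\widehat J(\bar v,\bar s)^*$, so the system is holomorphic in $(u,v,s)$. Suppose that $\|u\|,\|v\|\le\rho$ and $|s|\le h$. By tameness, each off-diagonal block differs from its initial value by at most $2c_0$. Since $\lambda\|S^{-1}\|^2\le1$, the upper left block differs from its initial value by at most $\|G-\Id\|\le c_0^2/(1-c_0^2)$. So the matrix in~\eqref{eq:kkt2} has an inverse of norm at most $3$. As $\|\widehat P(u)\|\le2c_0\rho/h$, we obtain $\|\dot u\|\le6c_0\rho/h$, and likewise for $\dot v$.

By Picard's theorem, the solution is holomorphic on $|s|<h$ and satisfies $\|u\|\le6c_0\rho$ there. Hence $\|x(s)\|\le1$ on this disc. For real $s$, uniqueness gives $v=\bar u$, so this is the solution of~\eqref{eq:kkt}. By Cauchy's estimates, the $k$th Taylor coefficient of $x$ has norm at most $h^{-k}$. The truncation error at $\tau\le h/2$ is thus at most $2^{-r}\le\varepsilon$.
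\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:repair}]
Let $\mcE'$ be the union of $\mcE$ and the invariant set on which $\|q\|_W$ or $\|p\|_W$ exceeds $M$. By Proposition~\ref{prop:flow} and Markov's inequality, $\nu(\mcE')\le\nu(\mcE)+C\e^{-L}$. For $X\notin\mcE'$, choose $U$ with $U\zeta=z$ and $\|U-\Id\|\le\varepsilon$. Then $\|q(z)\|\le\|q\circ U-q\|_W\le\D\varepsilon M$. So, unless $X'=\texttt{fail}$, the systems move by at most $\D\varepsilon M+2\sigma M\le M^{-8}$.

Let $\varphi$ be invariant with values in $[0,1]$, and define the invariant function
\[
\psi(q,p,\zeta):=\bbE_{g,g'}\,\varphi(q+\sigma\Pi_\zeta g,\;p+\sigma g',\;\zeta).
\]
Condition on a value of $X$ outside $\mcE'$. By invariance, $\varphi$ takes the same value at the output of \textsc{Repair} as at
\[
\big(\Pi_\zeta(q\circ U+\sigma g\circ U),\;p\circ U+\sigma g'\circ U,\;\zeta\big).
\]
Let $W$ be the space of pairs of systems whose first member vanishes at $\zeta$ and whose second is supported on $I$. The displayed pair of systems is Gaussian on $W$, with covariance $\sigma^2\Id$ and mean within $2\D\varepsilon M$ of $(q,p)$. The Gaussian in the definition of $\psi$ has the same covariance and mean $(q,p)$. Their total variation distance is at most $C\D\varepsilon M/\sigma\le C\e^{-L}$. Also, $\|g\|_W$ or $\|g'\|_W$ exceeds $M$ with probability at most $C\e^{-L}$. Hence
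\[
\bbE[\varphi(X')\mid X]\le\min\big\{1,\;\psi(\Phi_\alpha X)+\mathbf 1_{\mcE'}(X)+C\e^{-L}\big\}.
\]
The right-hand side is an invariant function of $X$ with values in $[0,1]$, and $\Phi_\alpha$ preserves $\nu$. Therefore
\[
\bbE\,\varphi(X')\le\eta+\int\psi\,\mathrm d\nu+\nu(\mcE)+C\e^{-L}.
\]

It remains to compare the integrals of $\psi$ and $\varphi$. Under $\nu$, given $\zeta$, the pair $(q,p)$ has a smooth density $\varrho$ on $W$, proportional to $\det(AA^*)\e^{-\|q\|_W^2-\|p\|_W^2}$. The gradient of $\ln\det(AA^*)$ has norm $2\|A^\dagger\|_F$. By Proposition~\ref{prop:sing},
\[
\int_W\|\nabla\varrho\|\le2\,\bbE\|(q,p)\|_W+2\,\bbE\|A^\dagger\|_F\le C\sqrt N .
\]
So a translation by a vector $v$ changes $\varrho$ by at most $C\sqrt N\|v\|$ in $L_1$. The added noise has mean norm at most $\sigma\sqrt{2N}$. Thus the two integrals differ by at most $C\sigma N\le C\e^{-L}$.
\end{proof}

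\subsection{Systems without linear equations}

\begin{cor}\label{cor:final}
Suppose that $d_i\ge2$ for all $i$. Then the average cost of \textsc{FastSolve} is $\Oh(\sqrt n\,N\log^{9/2}N)$. In particular, it is
\[
\Oh\big(N^{7/6}\log^{9/2}N\big)\qquad\text{and}\qquad\Oh\big(N^{1+\frac1{2\D}}\log^5N\big).
\]
For $n\geq2$ quadratic equations it is $\Oh(n^{7/2}\log^{9/2}n)$.
\end{cor}

\begin{proof}
We have $N\ge n\binom{n+2}2\ge n^3/2$, with equality in the first inequality for quadratic systems. With Theorem~\ref{theo:main}, this gives all the bounds except the one involving $\D$. For that one, we check that $n\le N^{1/\D}\log_2N$. If $n\le\D$, then $n\le\log_2N$. Otherwise $\D\le\log_2N$ and $N\ge(n/\D)^\D$.
\end{proof}

\begin{remark}
The bound of~\cite{La20} is $N^{1+o(1)}$ when both $n$ and $\D$ tend to infinity. By Corollary~\ref{cor:final}, it is enough that $\D$ does. Moreover, the cost is within a power of $\log N$ of the input size whenever $\D\ge\log n$, because then $n=\Oh(\log N)$ or $N^{1/\D}\le n^{1/\D}\e(1+n/\D)$ and the second bound can be read directly in terms of $\sqrt n$; we state only the simplest case, $\D\ge n$, in which $n\le\log_2N$ and the cost is $\Oh(N\log^5N)$.
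\end{remark}

\medskip
\noindent{\bf Correction to the last remark of Section~\ref{sec:under}.} Its clause concerning $\D\ge\log n$ is not proved and is withdrawn; nothing else in the paper uses it. What Corollary~\ref{cor:final} gives is a cost of $N^{1+o(1)}$ as $\D\to\infty$, and a cost of $\Oh(N\log^5N)$ when $\D\ge n$.

\end{document}
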